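\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\overline{M}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
\title{Algebraic cohomological field theories with nontautological values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}

\section{Introduction}

The {\em tautological cohomology}
$RH^*(\M_{g,n})\subset H^*(\M_{g,n})$
is spanned by the push-forwards of monomials in the $\psi$ and $\kappa$ classes along the gluing maps
$$\xi_A:\prod_{v\in V(A)}\M_{g(v),n(v)}\to\M_{g,n}$$
indexed by stable graphs $A$. We use rational coefficients, and call a cohomology class {\em algebraic} if it is a linear combination of classes of subvarieties. A tautological class $\gamma$ is algebraic. By [GP, Appendix], it also satisfies the {\em K\"unneth condition}
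\begin{equation}\label{K}
\xi_A^*(\gamma)\in\bigotimes_{v\in V(A)}RH^*(\M_{g(v),n(v)})
\end{equation}
for every graph $A$ with at least one edge.

Graber and Pandharipande [GP] found the first nontautological algebraic classes by showing that (\ref{K}) fails for certain loci of double covers. Further examples were given in [FP], [vZ], [L], and [AC+]. Each of these examples rests upon the nonalgebraic cohomology of a smaller moduli space, most often the holomorphic 11-form on $\M_{1,11}$.

Systems of classes with controlled boundary restrictions are supplied by cohomological field theories (CohFTs). Teleman [T] proved that semisimple CohFTs with unit have tautological values. Levine and Pandharipande [LP] conjectured the same for the Gromov--Witten theory of every nonsingular projective variety, see [R, Section 5.2] for the known cases. Pandharipande and Zvonkine [PZ] showed that the CohFT axioms do not imply this conclusion. Their example takes nonalgebraic values in $H^{11}(\M_{1,11})$. Gromov--Witten classes with algebraic insertions, however, are always algebraic.

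Two questions therefore remain.
\begin{enumerate}
\item[(i)] Must an algebraic class satisfying (\ref{K}) be tautological?
\item[(ii)] If all the values of a CohFT are algebraic, must they be tautological?
\end{enumerate}
The questions are related. In a CohFT with a nontautological value, a nontautological value on a moduli space of least dimension satisfies (\ref{K}). A negative answer to (ii) thus requires a class which the boundary test cannot detect. We show that both answers are negative.

Our classes come from curves of genus 3 with real multiplication. Let $F$ be a totally real cubic field which is not Galois over $\Q$. Abelian threefolds with multiplication by $\mathcal O_F$ define a cycle of middle dimension in the moduli space $A_3$ of principally polarized abelian threefolds. For each {\em odd} integer $a\geq 5$, we give this cycle a coefficient in the local system of highest weight $(2a,a,a)$ and cap off its cusps. Pulling back by the Torelli and Abel--Jacobi maps then produces a class
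$$\gamma_F\in H^{4a+6}(\M_{3,4a}).$$

\begin{tm}\label{main}
Let $F_1,\ldots,F_r$ be pairwise nonisomorphic fields as above. For all sufficiently large odd $a$:
\begin{enumerate}
\item[(i)] the classes $\gamma_{F_i}$ are algebraic,
\item[(ii)] they pull back to zero under the gluing map of every boundary divisor, except possibly the divisors of rational tails,
\item[(iii)] they are linearly independent modulo $RH^*(\M_{3,4a})$.
\end{enumerate}
\end{tm}

The restriction of $\gamma_F$ to a divisor of rational tails is a class of the same kind with fewer markings. Restricting repeatedly settles the first question.

\begin{tm}\label{converse}
For some $m$, there is a nontautological algebraic class in $H^*(\M_{3,m})$ which satisfies the K\"unneth condition {\rm(\ref{K})} on every boundary stratum.
\end{tm}

These restrictions can also be organized by a Frobenius algebra. A variant of the construction of [PZ] then settles the second question.

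\begin{tm}\label{cohft}
There is a CohFT with unit, on a purely even state space of finite dimension, whose values are all algebraic but not all tautological.
\end{tm}

\noindent In particular, the Levine--Pandharipande conjecture cannot be deduced from the CohFT axioms and the algebraicity of the virtual class, even for targets whose cohomology is entirely algebraic.

The main work is to prove that the cycles on $A_3$ are nonzero. Gross and Savin [GS] proposed Hilbert modular threefolds as the source of the Tate classes attached to automorphic forms on $G_2$. Such cycles with coefficients are studied in [CLR], where nonvanishing depends upon an archimedean hypothesis. General nonvanishing theorems for geodesic cycles, as in [MR] and [TW], pass to finite covers. Since we must remain at level one, we let the weight grow instead. The harmonic form dual to the cycle then concentrates near the cycle, and the problem becomes local.

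The argument does not give an explicit value of $a$. We do not know whether $\gamma_F$ vanishes on the divisors of rational tails, nor whether the theory of Theorem \ref{cohft} lifts to the Chow rings.

\section{Hilbert modular threefolds}

\subsection{The cycles}
Let $V=\Q^6$ with its standard symplectic form, let $\Gamma=\Sp_6(\Z)$, and let $D$ be the Siegel upper half space. Then $A_3$ is the orbifold $\Gamma\backslash D$. We denote a representation of $\Sp(V)$ and its local system by the same letter, and write $V_\mu$ for the irreducible representation of highest weight $\mu$.

Fix an odd integer $a\geq5$, and set
$$n=4a,\qquad\lambda=(2a,a,a).$$
Choose a summand $W\subset V^{\otimes n}$ isomorphic to $V_\lambda$. The symplectic form induces a symmetric form $Q$ on $V^{\otimes n}$ which is nondegenerate on $W$.

Let $F$ be a totally real cubic field which is not Galois, with different $\mathfrak d$. Identify $\Z^6$ with $\mathcal O_F\oplus\mathfrak d^{-1}$, equipped with the form $\mathrm{Tr}(xy'-x'y)$. The centralizer of $F$ in $\Sp(V)$ is
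$$H=\mathrm{Res}_{F/\Q}\SL_2,\qquad H(\R)=\SL_2(\R)^3.$$
Its symmetric space $D_H\subset D$ is a totally geodesic product of three half planes. Let $\Gamma_H=\Gamma\cap H(\Q)$. The map
$$Z=\Gamma_H\backslash D_H\to A_3$$
is finite and unramified, of codimension 3.

Each $\sigma\in F$ is self-adjoint and so determines an $H$-invariant bivector $\sigma^\sharp\in\wedge^2V$. The elements of trace zero give a plane of invariants in $V_{1,1,0}$. The determinant of this plane is an invariant line in
$$\wedge^2V_{1,1,0}=V_{2,1,1}\oplus\Sym^2V.$$
The line lies in $V_{2,1,1}$, since $\Sym^2V$ has no $H$-invariants. Cartan powers of a nonzero vector are nonzero, so the $a$th Cartan power of a generator is a nonzero $H$-invariant vector $v\in W$. Regard $v$ as an element of $H^0(Z,W)$, and let
$$[Z,v]\in H^6(A_3,W)$$
be its Gysin image.

\begin{pr}\label{nonvan}
Let $F_1,\ldots,F_r$ be pairwise nonisomorphic. For all sufficiently large $a$, the associated classes $[Z_i,v_i]$ are linearly independent in $H^6(A_3,W)$.
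\end{pr}

\noindent The proof is given in Section \ref{analysis}. The parity of $a$ is used only in the next two lemmas.

\subsection{The cusps}
Let $\infty$ be the zero-dimensional stratum of the Satake compactification $A_3^*$. Let $\Phi$ be the family of subsets of $A_3$ which are closed in $A_3^*\setminus\{\infty\}$. An $F$-stable isotropic subspace of $V$ has dimension 0 or 3, so all the cusps of $Z$ map to $\infty$. Hence $[Z,v]$ is naturally defined in the group $H^6_\Phi(A_3,W)$ with supports in $\Phi$. We cap off the cusps in the manner of [FM].

\begin{lm}\label{cap}
There is a class $y_F\in H^6_c(A_3,W)$ whose image in $H^6_\Phi(A_3,W)$ is $[Z,v]$.
\end{lm}

\begin{proof}
By Poincar\'e duality, we may work with chains with coefficients in $W$. The space $Z$ is the union of a compact core and finitely many ends $\Sigma\times[1,\infty)$. Each end corresponds to an $F$-line in $V$, which we may move by $\Gamma$ to the standard Lagrangian. The stabilizer of the latter is
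$$\Gamma_P=N\rtimes\mathrm{GL}_3(\Z),\qquad N\cong\Z^6.$$
The end maps to $\Gamma_P\backslash D$ and is swept out from $\Sigma$ by the flow $x+iy\mapsto x+ity$, for $t\geq 1$.

We claim the class of $(\Sigma,v)$ in $H_5(\Gamma_P,W)$ is zero. The orbifold fundamental group of $\Sigma$ is an extension of a group of units of rank 2 by a subgroup of $N$. The class therefore lies in the step of the Hochschild--Serre filtration whose graded pieces are subquotients of
\begin{equation}\label{HS}
H_i\big(\SL_3(\Z),H_{5-i}(N,W)\big),\qquad i=0,1,2.
\end{equation}
The modules $H_j(N,W)$ are given by Kostant's theorem [BW, III.3]. Up to duality and twist, their constituents have infinitesimal characters obtained by changing signs in
$$\lambda+\rho=(2a+3,\,a+2,\,a+1).$$
Changing the first, second, or third sign contributes 3, 2, or 1 to $j$. Thus $H_5(N,W)$ is a nontrivial irreducible representation of $\SL_3$, and $H_3(N,W)$ is the sum of $\Sym^{3a+3}\Q^3$ and its dual.

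The group (\ref{HS}) vanishes for $i=0$ by Zariski density. It vanishes for $i=1$ since $\SL_3(\Z)$ has no first cohomology in any finite-dimensional rational representation [BMS, \S16]. Finally, for {\em even} $k>0$, the second cohomology of $\SL_3(\Z)$ with coefficients in $\Sym^k\Q^3$ or its dual is zero. Indeed, there is no inner cohomology since the module is not self-dual, and the Eisenstein cohomology lies in degree 3 [BHHM]. As $3a+3$ is even, the claim follows.

Choose a compact chain $b$ in $\Gamma_P\backslash D$ with boundary $(\Sigma,v)$. Under the flow, the support of $b$ tends uniformly to $\infty$. So $b$ sweeps out a 7-chain in $A_3$ with support in $\Phi$, which is a homology between the end and $\pm b$. Replacing every end in this way yields a compact cycle.
\end{proof}

\subsection{The product locus}

\begin{lm}\label{product}
$H^6_c(A_1\times A_2,W)=0$.
\end{lm}

\begin{proof}
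By the branching rule for $\Sp_4\subset\Sp_6$ [GW, Theorem 8.1.5], every summand $\Sym^k\boxtimes V_{\mu_1,\mu_2}$ of the restriction of $W$ satisfies
$$\mu_1\geq\lambda_3=a=\lambda_2\geq\mu_2.$$
If $\mu_1=\mu_2$, both therefore equal the odd number $a$. By Petersen's calculation [P, Theorem 2.1],
$$H^j_c(A_2,V_{\mu_1,\mu_2})=0\quad\text{for all } j\geq4,$$
unless $\mu_1$ and $\mu_2$ are equal and even. The cohomology of $A_1$ lies in degrees at most 2, so the K\"unneth formula gives the result.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Abel--Jacobi pull-backs}
Let $X\to A_3$ be the universal abelian variety. Identify $V$ with the first cohomology of the fibers and with its own dual. There is a unique class
$$s\in H^1(X,V)$$
which restricts to the identity of $V$ on each fiber and vanishes on the zero section.

For a finite set $S$, the Torelli map $t:M^{ct}_{3,S}\to A_3$ from the locus of curves of compact type is proper. Each $p\in S$ determines a lift
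$$\mathrm{aj}_p:M^{ct}_{3,S}\to X,$$
given by the twist of $\mathcal O(4p)\otimes\omega^{-1}$ of multidegree zero. On a component $Y$ of the curve, the twist is the divisor class
\begin{equation}\label{aj}
4p_Y-K_Y-\sum_q2h_q\,q.
\end{equation}
Here $p_Y$ is the point of $Y$ closest to $p$, the sum is over the nodes on $Y$, and $h_q$ is the genus of the subcurve attached at $q$. Set $u_p=\mathrm{aj}_p^*(s)$.

Let $y\in H^6_c(A_3,W)$, and let $\phi:\{1,\ldots,n\}\to S$ be any map. The class
\begin{equation}\label{def}
Q\big(t^*y,\ u_{\phi(1)}\otimes\cdots\otimes u_{\phi(n)}\big)
\end{equation}
has compact support in $M^{ct}_{3,S}$. Denote its extension by zero by
$$\gamma_\phi(y)\in H^{n+6}(\M_{3,S}).$$
We omit $\phi$ when it is the identity, and define $\gamma_F=\gamma(y_F)$.

\begin{lm}\label{rules}
The classes $\gamma_\phi(y)$ obey three rules:
\begin{enumerate}
\item[(i)] They are compatible with pull-back by the map forgetting a marking outside the image of $\phi$.
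\item[(ii)] The pull-back to $\M_{3,(S\setminus I)\cup\{*\}}\times\M_{0,I\cup\{\bullet\}}$ is $\gamma_{\phi'}(y)\otimes1$, where $\phi'$ is obtained from $\phi$ by collapsing $I$ to $*$.
\item[(iii)] The pull-back under the gluing map of any other boundary divisor is zero.
\end{enumerate}
\end{lm}

\begin{proof}
Parts (i) and (ii) follow from (\ref{aj}). The divisor of irreducible nodal curves is disjoint from $M^{ct}_{3,S}$. On the compact type part of a divisor with genus splitting $1+2$, the map $t$ factors through a proper map to $A_1\times A_2$. The pull-back of $y$ then vanishes, with compact supports, by Lemma \ref{product}.
\end{proof}

Part (ii) of Theorem \ref{main} is a special case.

\subsection{Algebraicity}
We will twice use a theorem of Deligne [D, 8.2.8]. Let $E\to\M_{3,S}$ be a morphism from a smooth proper, possibly disconnected, Deligne--Mumford stack. Then a class which vanishes on the complement of the image is pushed forward from $E$.

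\begin{lm}\label{alg}
For every $\phi$, the class $\gamma_\phi(y_F)$ is algebraic.
\end{lm}

\begin{proof}
Let $X^n_Z$ be the pull-back to $Z$ of the fiber power $X^n$, and let $s_i$ be the class $s$ on the $i$th factor. For $\sigma\in\mathcal O_F$ and $i\neq j$, the contraction of $s_i\otimes s_j$ with $\sigma^\sharp$ is algebraic. It is proportional to the first Chern class of the rigidified Poincar\'e bundle pulled back by $(x_i,\sigma x_j)$. Indeed, both classes have weight one under multiplication by integers in each of the two factors. By the Leray spectral sequence, such classes of degree 2 are determined by their restriction to a fiber.

By the first fundamental theorem of invariant theory for $\SL_2$, the vector $v\in V^{\otimes n}$ is a linear combination of products of tensors $\sigma^\sharp$. Hence $Q(v,s_1\otimes\cdots\otimes s_n)$ is algebraic on $X_Z^n$. Push a representing cycle forward to $X^n$, and take its refined pull-back under $(\mathrm{aj}_{\phi(1)},\ldots,\mathrm{aj}_{\phi(n)})$. We obtain a cycle $\zeta$ supported over the image of $Z$. By the projection formula, its class with these supports is (\ref{def}) with $y$ replaced by $[Z,v]$.

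The Torelli map extends to $\M_{3,S}\to A_3^*$. Let $U$ be the complement of the fiber over $\infty$. Preimages of members of $\Phi$ are closed in $U$, so (\ref{def}) defines a map
$$H^6_\Phi(A_3,W)\to H^{n+6}(U).$$
By Lemma \ref{cap}, the difference $\gamma_\phi(y_F)-[\overline\zeta]$ vanishes on $U$. The complement of $U$ consists of the curves with only rational components. By Deligne's theorem, the difference is pushed forward from products of spaces $\M_{0,m}$. All the cohomology of these is algebraic [K].
\end{proof}

Part (i) of Theorem \ref{main} is proven.

\subsection{Comparison with tautological classes}
Part (iii) follows from Proposition \ref{nonvan} and the next lemma, applied to linear combinations of the $y_{F_i}$. The proof uses tautological classes with twisted coefficients, as in [PTY].

\begin{lm}\label{nottaut}
If $\gamma(y)$ is tautological, then the image of $y$ in $H^6(A_3,W)$ is zero.
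\end{lm}

\begin{proof}
Let $\pi:C\to M_3$ be the universal curve, with its class $u\in H^1(C,V)$. On a fiber, $u$ is four times the identity. So $\pi_*(u\otimes u)$ is a nonzero multiple of the symplectic tensor.

For $\alpha\in H^{n+6}(\M_{3,n})$, restrict to the locus $M^{rt}_{3,n}$ of curves with rational tails, multiply by $u_1\otimes\cdots\otimes u_n$, push forward to $M_3$, and project orthogonally from $V^{\otimes n}$ to $W$. Call the result
$$p(\alpha)\in H^6(M_3,W).$$
The $u_i$ are pulled back along the proper birational map $M^{rt}_{3,n}\to C^n$ to the fiber power. Integrating one factor at a time shows that $p(\gamma(y))$ is a nonzero multiple of the pull-back of $y$ to $M_3$.

We claim $p$ annihilates tautological classes. Their push-forwards to $C^n$ are polynomials in the $\kappa$ classes, the cotangent classes, and the diagonals. Each monomial is a multiple of a product over the blocks $I$ of a partition of $\{1,\ldots,n\}$, in which $I$ contributes its small diagonal times a power $\psi^{m_I}$. Before projection to $W$, the result of the integration is a monomial in the $\kappa$ classes times the product of the classes
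$$\pi_*\big(\psi^{m_I}u^{\otimes I}\big)\in H^{2m_I+|I|-2}(M_3,V^{\otimes I}).$$
If the degree $2m_I+|I|-2$ is positive, it is at least $|I|/3$. The total degree is 6 and $n>18$, so some factor has degree at most 0. That factor is either zero or $\pi_*(u\otimes u)$. Since $V_\lambda$ does not occur in $V^{\otimes(n-2)}$, the projection to $W$ vanishes. The claim is proven.

Suppose $\gamma(y)$ is tautological. Then $y$ pulls back to zero on $M_3$, and $\gamma(y)$ vanishes on $M^{rt}_{3,n}$ by (\ref{def}). By Deligne's theorem, $\gamma(y)$ is pushed forward from the divisors of Lemma \ref{rules}(iii). Hence
$$\int_{\M_{3,n}}\gamma(y)\,\gamma(y')=0\qquad\text{for all }y'\in H^6_c(A_3,W).$$
We may also evaluate this integral by pushing forward to $A_3$. The class $t_*\big(\bigotimes_i u_i\otimes u_i\big)$ has degree 0, so it may be computed over a general point. It is a nonzero multiple of the $n$th power of the symplectic tensor. The integral is thus a nonzero multiple of $\int_{A_3}Q(y,y')$, and Poincar\'e duality finishes the proof.
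\end{proof}

\section{Proof of Theorems \ref{converse} and \ref{cohft}}

Fix $F$ and $a$ for which $\gamma_F$ is nontautological, and write $\gamma_\phi=\gamma_\phi(y_F)$.

\subsection{Proof of Theorem \ref{converse}}
Choose a set $S$ of least cardinality for which some $\gamma_\phi\in H^*(\M_{3,S})$ is nontautological. The class is algebraic by Lemma \ref{alg}. By Lemma \ref{rules}, its pull-back to a boundary divisor is either zero or $\gamma_{\phi'}\otimes1$, and $\gamma_{\phi'}$ is tautological by the choice of $S$. So (\ref{K}) holds for graphs with one edge. Every deeper gluing map factors through one of these, and tautological classes satisfy (\ref{K}). \qed

\subsection{A Frobenius algebra}
Recall that a {\em CohFT with unit} consists of a vector space $B$ of finite dimension, a nondegenerate symmetric form $\eta$, an element $1\in B$, and permutation equivariant maps
$$\Omega_{g,m}:B^{\otimes m}\to H^*(\M_{g,m}),\qquad 2g-2+m>0.$$
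Pull-back along either type of gluing map must be given by inserting the bivector $\eta^{-1}$ at the node. Inserting $1$ must be given by the forgetful pull-back, and $\Omega_{0,3}(x,x',1)=\eta(x,x')$.

Let $R=\Q[e_1,\ldots,e_n]/(e_1^2,\ldots,e_n^2)$, with monomial basis $e_I$ indexed by the subsets of $\{1,\ldots,n\}$. Let $R^*$ be the dual module, with dual basis $e^I$. Form the commutative algebra
$$B=R\oplus R^*,\qquad R^*\cdot R^*=0.$$
Let $\epsilon:B\to\Q$ be the coefficient of $e^\emptyset$. The form $\eta(x,x')=\epsilon(xx')$ is nondegenerate, and
\begin{equation}\label{eta}
\eta^{-1}=\sum_I\big(e_I\otimes e^I+e^I\otimes e_I\big).
\end{equation}
Like every commutative Frobenius algebra, $B$ determines a CohFT with unit in degree 0,
$$\omega_{g,m}(x_1,\ldots,x_m)=\epsilon(x_1\cdots x_m\,h^g),\qquad h=2\sum_Ie_Ie^I\in R^*.$$

\subsection{Proof of Theorem \ref{cohft}}
Define $\Lambda_m:B^{\otimes m}\to H^*(\M_{3,m})$ on basis vectors as follows. If $I_1,\ldots,I_m$ are the fibers, possibly empty, of a map $\phi:\{1,\ldots,n\}\to\{1,\ldots,m\}$, set
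$$\Lambda_m(e_{I_1},\ldots,e_{I_m})=\gamma_\phi.$$
On all other tuples of basis vectors, let $\Lambda_m$ be zero. In particular, $\Lambda_m$ vanishes whenever an argument lies in $R^*$. Put
$$\Omega_{3,m}=\omega_{3,m}+\Lambda_m,\qquad\Omega_{g,m}=\omega_{g,m}\ \text{ for }g\neq3.$$
The values are algebraic by Lemma \ref{alg}, and
$$\Omega_{3,n}(e_1,\ldots,e_n)=\gamma_F$$
is nontautological. Equivariance is clear, and the unit axiom follows from Lemma \ref{rules}(i). As $\omega$ is a CohFT, it remains to compare the terms involving $\Lambda$ in the gluing axioms.

For a nonseparating node, the pull-back of $\Lambda$ vanishes by Lemma \ref{rules}(iii). The insertion of $\eta^{-1}$ in $\Lambda$ vanishes by (\ref{eta}).

For a separating node with genus splitting $1+2$, the pull-back of $\Lambda$ is zero, and $\Lambda$ occurs on neither factor.

Consider finally a splitting $3+g'$. A factor $\Lambda$ must receive a vector $e_I$ at the node, so the other factor receives $e^I$. If $g'>0$, the other factor is zero, since $e^Ih=0$ and $\Lambda$ vanishes on $R^*$. This is as required in total genus greater than 3. If $g'=0$, the sum over $I$ is
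$$\Lambda_{k+1}(x_1,\ldots,x_k,\ x_{k+1}\cdots x_m)\otimes1,$$
where $x_{k+1},\ldots,x_m$ are the insertions on the rational tail. For basis vectors, this vanishes unless the $x_j$ are monomials $e_{I_j}$ with the $I_j$ partitioning $\{1,\ldots,n\}$. In that case, it is $\gamma_{\phi'}\otimes 1$. By Lemma \ref{rules}(ii), it always equals the pull-back of $\Lambda_m(x_1,\ldots,x_m)$. \qed

\section{Proof of Proposition \ref{nonvan}}\label{analysis}

From now on the coefficients are real. The letters $c$ and $C$ denote positive constants, varying from line to line, which do not depend on $a$.

\subsection{The Laplacian}
Let $G=\Sp_6(\R)$ and $K=U(3)$. Equip $D=G/K$ with an invariant metric and the flat bundle $W$ with its Hodge metric. The center of $K$ decomposes $W_{\mathbb C}$ into orthogonal weight spaces $W^j$, which define smooth subbundles. The form $Q$ pairs $W^j$ with $W^{-j}$. The Laplacian $\Delta$ on $W$-valued forms commutes with the projections to the $W^j$. This fact and the following estimate are proven in the Appendix.

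\begin{pr}\label{gap}
There is a constant $c_0>0$ with the following property. For all large $a$ and every discrete subgroup $\Gamma'\subset G$, the spectrum of $\Delta$ on square integrable $W^0$-valued $6$-forms on $\Gamma'\backslash D$ lies in $\{0\}\cup[c_0a,\infty)$.
\end{pr}

We approximate the harmonic projection $\Pi$ by operators of finite propagation, following [CGT]. For $\ell>0$, let
$$\varepsilon=\frac{2}{\sqrt{c_0a}},\qquad
f_\ell(x)=\Big(\frac{\sin\varepsilon x}{\varepsilon x}\Big)^{\lfloor \ell/\varepsilon\rfloor},\qquad
P_\ell=f_\ell(\sqrt\Delta).$$
The Fourier transform of $f_\ell$ is supported in $[-\ell,\ell]$. Since waves travel at unit speed, $P_\ell$ enlarges supports by at most $\ell$. It therefore acts $G$-equivariantly on all smooth forms on $D$, compatibly with passage to quotients. On $L^2$, it is self-adjoint of norm at most 1, and $\Pi P_\ell=\Pi$. On $W^0$-valued 6-forms, Proposition \ref{gap} gives
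\begin{equation}\label{approx}
\|P_\ell-\Pi\|\leq2e^{-c\ell\sqrt a}.
\end{equation}

\subsection{Thom forms}
Consider a single field $F$. At each point of $D_H$, the center of the stabilizer in $G$ lies in $H(\R)$. Hence $v$ lies in $W^0$ along $D_H$. Its length there is constant, and we rescale it to be 1. Then $Q(v,v)=\pm1$. A fixed element of the Lie algebra acts on $W$ with norm $O(a)$, so $|v|\leq C$ within distance $1/a$ of $D_H$.

The exponential map identifies $D$ with the normal bundle $\mathcal N$ of $D_H$. Choose an $H(\R)$-invariant Thom form supported in the unit disk bundle. Let $\theta$ be its pull-back under multiplication by $a$ in the fibers, and set
$$\tau=\theta\otimes v.$$
The 6-form $\tau$ is closed, $H(\R)$-invariant, and supported within distance $1/a$ of $D_H$. It satisfies $|\tau|\leq Ca^6$. The locally finite sum
$$\Theta=\sum_{g\in\Gamma_H\backslash\Gamma}g^*\tau$$
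is a closed form on $A_3$ representing a nonzero multiple of $[Z,v]$. It is integrable because $Z$ has finite volume.

\begin{lm}\label{growth}
For a fixed point $x_0\in D$, we have $|\Theta(x)|\leq Ca^6e^{C\,d(x_0,x)}$.
\end{lm}

\begin{proof}
Let $\sigma\in\mathcal O_F$ generate $F$. The coset of $g$ is determined by the integral matrix $g^{-1}\sigma g$. The Hodge norm of this matrix along $g^{-1}D_H$ is a constant independent of $g$. If $g^*\tau$ is nonzero at $x$, its norm at $x_0$ is therefore at most $Ce^{C\,d(x_0,x)}$. The bound follows by counting integral matrices.
\end{proof}

\subsection{The local estimate}
Let $\Gamma'\subset H(\R)$ be a product of three torsion free cocompact lattices in $\SL_2(\R)$. The complete manifold $Y=\Gamma'\backslash D$ is a vector bundle over $Y_H=\Gamma'\backslash D_H$, a product of three compact curves. The form $\tau$ descends to a compactly supported form on $Y$.

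Fix $\delta>0$, and let $\beta$ be the $W^0$-component of $P_\delta\tau$. It is $H(\R)$-invariant. For $a>1/\delta$, it is supported within distance $2\delta$ of $D_H$.

\begin{lm}\label{local}
$ca^{-6}\leq\|\beta\|_{L^2(Y)}\leq Ca^6$.
\end{lm}

\begin{proof}
The upper bound holds since $\|\tau\|_{L^2(Y)}\leq Ca^6$.

Along $Y_H$, the tangent bundle of $Y$ is $\Sym^2(L_1\oplus L_2\oplus L_3)$, where $L_i^2$ is the tangent bundle of the $i$th curve. With $l_i=c_1(L_i)$, we find
$$\int_{Y_H}c_3(\mathcal N)=\int_{Y_H}(l_1+l_2)(l_1+l_3)(l_2+l_3)=2\int_{Y_H}l_1l_2l_3\neq0.$$
Call this number $e$. For every closed $W$-valued 6-form $\alpha$ on $Y$, the Thom property gives
\begin{equation}\label{thom}
\int_YQ(\alpha\wedge\tau)=\int_{Y_H}Q(\alpha,v).
\end{equation}
For $\alpha=\tau$, the value is $\pm e$. The same is true for $\alpha=\Pi\tau$, because $\tau-\Pi\tau$ is an $L^2$ limit of exact forms.

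The $W^j$-components of $\Pi\tau$ are harmonic and square integrable, hence closed. By (\ref{thom}), only the component with $j=0$ contributes to the integral. That component is $\Pi\beta$. Therefore
$$|e|\leq\|\Pi\beta\|\,\|\tau\|\leq Ca^6\|\beta\|.\qedhere$$
\end{proof}

\subsection{Harmonic test forms}
We return to the fields $F_1,\ldots,F_r$ and add subscripts to the notation.

If $g\in\Gamma$ carries $D_{H_j}$ onto $D_{H_i}$, it conjugates $H_j(\R)$ to $H_i(\R)$, since these groups are generated by the transvections along the two subspaces. It then conjugates $F_j$ to $F_i$. So $i=j$, and $g\in\Gamma_{H_i}$ because $F_i$ has no nontrivial automorphisms. The translates appearing in the sums $\Theta_1,\ldots,\Theta_r$ are thus all distinct, and a general point $x_i\in D_{H_i}$ has stabilizer $\pm1$ in $\Gamma$.

The translates form a locally finite family. We may therefore choose $x_i$ and $\delta$, independently of $a$, so that the ball $B(x_i,5\delta)$ embeds in $\Gamma\backslash D$ and meets no translate other than $D_{H_i}$. For $a>1/\delta$,
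\begin{equation}\label{ball}
\Theta_j=\delta_{ij}\,\tau_i\quad\text{on }B(x_i,4\delta).
\end{equation}

Let $\chi_i:D_{H_i}\to[0,1]$ be a nonzero smooth function supported within distance $\delta$ of $x_i$. Extend it to $D$ by the normal projection. The $W^0$-valued form
$$b_i=\chi_i\beta_i$$
is supported in $B(x_i,3\delta)$. Since $-1$ acts trivially on $W$, we may regard $b_i$ as a form on $A_3$. By invariance, the push-forward of the measure $|\beta_i|^2$ to $D_{H_i}$ is a constant multiple of the volume. Lemma \ref{local} and (\ref{ball}) then give
\begin{equation}\label{mainterm}
\|b_i\|\leq Ca^6,\qquad
\langle P_\delta b_i,\Theta_j\rangle=\delta_{ij}\,m_i,\qquad
m_i=\int\chi_i|\beta_i|^2\geq ca^{-12}.
\end{equation}

Let $\varphi_i=\Pi b_i$ be the harmonic projection on $A_3$. We estimate $\varphi_i-P_\delta b_i$ on the ball $E_0=B(x_i,4\delta)$ and on the shells
$$E_k=\{x\in A_3:\ (k+3)\delta\leq d(x_i,x)<(k+4)\delta\},\qquad k\geq1.$$
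On $E_0$, we apply (\ref{approx}) directly. On $E_k$, both $P_\delta b_i$ and $P_{k\delta}b_i$ vanish, so
$$\varphi_i-P_\delta b_i=(\Pi-P_{k\delta})b_i$$
there. Thus, for all $k\geq0$,
$$\|\varphi_i-P_\delta b_i\|_{L^2(E_k)}\leq Ca^6e^{-c(k+1)\sqrt a}.$$
As $A_3$ has finite volume, Lemma \ref{growth} gives $\|\Theta_j\|_{L^2(E_k)}\leq Ca^6e^{Ck}$. Summing over $k$, we obtain for large $a$
$$\langle\varphi_i,\Theta_j\rangle=\delta_{ij}\,m_i+O\big(a^{12}e^{-c\sqrt a}\big).$$
By (\ref{mainterm}), the matrix $\langle\varphi_i,\Theta_j\rangle$ is invertible for large $a$.

\subsection{Passage to cohomology}
Applying the Hodge star and the Weil operator to $\varphi_i$, we obtain a square integrable harmonic 6-form $\varphi_i'$ with
$$\langle\varphi_i,\Theta_j\rangle=\int_{A_3}Q(\varphi_i'\wedge\Theta_j).$$

We claim $\varphi_i'$ is cuspidal. By [BG], it comes from representations in the discrete spectrum whose archimedean component has nonzero $(\mathfrak g,K)$-cohomology in degree 6 with coefficients in $W$. By [VZ], these components are modules $A_{\mathfrak q}(\lambda)$ for which the roots of the Levi subgroup are orthogonal to an extremal weight of $W$. Only one pair of roots is orthogonal to $(2a,a,a)$. So the Levi subgroup is either compact or has compact dual $\mathbb P^1$. In the second case, the cohomology is that of $\mathbb P^1$ placed in degrees 5 and 7. Hence the Levi subgroup is compact, and the module is in the discrete series. A representation in the discrete spectrum with tempered archimedean component is cuspidal [W], which proves the claim.

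Cusp forms are fast decreasing, and the complex of fast decreasing forms computes cohomology with compact supports [B, \S5]. We may therefore write
$$\varphi_i'=\alpha_i+d\nu_i,$$
with $\alpha_i$ closed of compact support, and with $\nu_i$ and $d\nu_i$ bounded. The form $\Theta_j$ is closed and integrable, and $A_3$ is complete. Stokes' theorem, applied with cutoff functions of bounded gradient, shows that $d\nu_i$ pairs to zero with $\Theta_j$.

The Poincar\'e pairings of the classes $[\alpha_i]\in H^6_c(A_3,W)$ with the classes $[\Theta_j]\in H^6(A_3,W)$ thus form an invertible matrix. Proposition \ref{nonvan} follows. \qed

\appendix
\section{The spectral gap}

Spectral gaps for large weights are a familiar tool, see [MP]. Our weight lies on a wall, so we give the argument in full.

\subsection{The Bochner formula}
Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and normalize the invariant form so that it induces the standard inner product on weights. The positive roots are the compact roots $e_i-e_j$ for $i<j$ and the six noncompact roots $e_i+e_j$ for $i\leq j$. Let $\rho$ and $\rho_c$ be the half sums of the positive roots and of the compact positive roots.

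A $W$-valued $q$-form is a $K$-equivariant function on $\Gamma'\backslash G$ with values in $\wedge^q\mathfrak p^*\otimes W$. By Kuga's lemma [BW, II.2], $\Delta$ is the difference between a scalar and the Casimir operator acting on functions. It therefore commutes with the projections to the $W^j$.

Let $X_i$ be an orthonormal basis of $\mathfrak p$, and let
$$\partial=\sum_i(X_i^*\wedge\,\cdot\,)\otimes X_i.$$
The differential $d$ is the sum of $\partial$ and an operator preserving each $W^j$. So $d$ and $d^*$ change $j$ by at most 2. By Matsushima and Murakami [MM], see also [BW, II.2],
$$\Delta\geq\mathcal H=\partial\partial^*+\partial^*\partial$$
on forms of compact support. Expanding the anticommutator gives
\begin{equation}\label{H}
\mathcal H=\langle\lambda,\lambda+2\rho\rangle-\tfrac12C_W-\tfrac12C_{\wedge\otimes W}+\tfrac12C_\wedge.
\end{equation}
Here $C_W$, $C_{\wedge\otimes W}$, and $C_\wedge$ are the nonnegative Casimir operators of $K$ on $W$, on $\wedge^q\mathfrak p^*\otimes W$, and on $\wedge^q\mathfrak p^*$.

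\subsection{Forms of odd degree}

\begin{lm}\label{odd}
There is a constant $c_0>0$ such that $\mathcal H\geq c_0a$ on $\wedge^q\mathfrak p^*\otimes W^j$ whenever $q$ is odd, $|j|\leq2$, and $a$ is large.
\end{lm}

\begin{proof}
Let $\mu$ be the highest weight of a $K$-type in $W^j$, so $\mu_1+\mu_2+\mu_3=j$. Each $K$-type in its product with $\wedge^q\mathfrak p^*$ has highest weight $\mu+\xi$, for a weight $\xi$ of $\wedge^q\mathfrak p^*$. On this $K$-type, (\ref{H}) yields
$$\mathcal H\geq|\lambda|^2-|\mu|^2+\langle\lambda,2\rho\rangle-\langle\mu,2\rho_c+\xi\rangle-C.$$
The weight $\xi$ is a combination of the six noncompact positive roots with coefficients $0$ or $\pm1$. Since $q$ is odd, at least one coefficient is 0. Hence
$$\langle\mu,2\rho_c+\xi\rangle
\leq\sum_{\alpha>0}|\langle\mu,\alpha\rangle|-\min_{i\leq k}|\mu_i+\mu_k|
\leq\langle\lambda,2\rho\rangle-\min_{i\leq k}|\mu_i+\mu_k|.$$
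The point $\nu=\mu/a$ lies in the convex hull of the signed permutations of $(2,1,1)$. We have shown
$$\mathcal H\geq a\,f(\nu)-C,\qquad f(\nu)=6-|\nu|^2+\min_{i\leq k}|\nu_i+\nu_k|.$$
The term $6-|\nu|^2$ is positive except at the vertices of the hull. The vertices with coordinate sum zero are the permutations of $\pm(2,-1,-1)$, where $f=1$. So $f$ is positive on the slice $\nu_1+\nu_2+\nu_3=0$. By compactness, $f$ has a positive lower bound near this slice. As $|\nu_1+\nu_2+\nu_3|\leq2/a$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{gap}}
Since $\Gamma'\backslash D$ is complete, $\Delta$ is essentially self-adjoint. By Lemma \ref{odd}, its spectrum on forms of odd degree with values in $W^{-2}\oplus W^0\oplus W^2$ lies in $[c_0a,\infty)$.

Let $\alpha$ be a $W^0$-valued 6-form in the spectral subspace of the interval $(0,c_0a)$. Then $d\alpha$ and $d^*\alpha$ are forms of odd degree with values in $W^{-2}\oplus W^0\oplus W^2$, and they lie in the spectral subspace of the same interval. Both must vanish. So $\Delta\alpha=0$, and therefore $\alpha=0$. \qed

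\end{document}
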